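\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\covD}{\mathbf D}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\ud}{\mathrm d}
\newcommand{\gmm}{\gamma}
\newcommand{\omg}{\omega}
\newcommand{\lmb}{\lambda}
\newcommand{\veps}{\varepsilon}
\newcommand{\aleq}{\lesssim}
\newcommand{\calA}{\mathcal A}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calR}{\mathcal R}
\newcommand{\calT}{\mathcal T}
\newcommand{\calU}{\mathcal U}
\newcommand{\calV}{\mathcal V}
\newcommand{\calX}{\mathcal X}
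\newcommand{\calY}{\mathcal Y}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\sfd}{\mathsf d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pfstep}[1]{\vspace{.5em}\noindent{\bf #1.} }

\begin{document}

\title[Blow-up for (5+1)-d MKG]{Finite time blow-up for the (5+1)-dimensional Maxwell-Klein-Gordon equation with a vector-valued charged field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On $\bbR^{1+4}$, where the Maxwell-Klein-Gordon equation (MKG) is energy critical, all finite energy solutions are global by theorems of Oh--Tataru and Krieger--L\"uhrmann. We prove that on $\bbR^{1+5}$, and hence in every energy supercritical dimension, (MKG) has smooth compactly supported data of arbitrarily small energy which blow up in finite time, provided that the charged field has sufficiently many components. No potential or external current is added. The singularity is an exact self-similar solution which is smooth across the light cone. It describes a ring of current that is confined by its own magnetic field and shrinks to a point as it loses energy by tunneling.
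\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this article is to construct smooth solutions of the Maxwell-Klein-Gordon equation which become singular in finite time, in all dimensions above the energy critical one. The gauge group is $\mathrm U(1)$, and the charged field takes values in $\bbC^N$ with $N$ large. We recall the system in Section~\ref{subsec:bg}, state the results in Section~\ref{subsec:result}, and compare them with earlier work in Section~\ref{subsec:history}. The proof is outlined in Section~\ref{sec:overview}.

\subsection{The Maxwell-Klein-Gordon system}\label{subsec:bg}
We equip $\bbR^{1+d}$ with the metric of signature $(-,+,\dots,+)$. Given a real 1-form $A$ and a map $\phi:\bbR^{1+d}\to\bbC^N$, put $F=\ud A$ and $\covD_\mu=\rd_\mu+iA_\mu$. The Maxwell-Klein-Gordon system with $N$ components, also known as massless scalar electrodynamics with $N$ flavors, is
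\begin{equation}\label{eq:MKG}\tag{MKG}
\rd^\mu F_{\nu\mu}=\Im(\phi\cdot\overline{\covD_\nu\phi}),\qquad \covD^\mu\covD_\mu\phi=0 .
\end{equation}
It is invariant under the gauge transformations $(A,\phi)\mapsto(A-\ud\chi,e^{i\chi}\phi)$ and under constant $\mathrm U(N)$ rotations of $\phi$. An \emph{initial data set} $(a,e,f,g)$ prescribes $(A_j,F_{0j},\phi,\covD_t\phi)$ at one time, and must satisfy the Gauss equation
\begin{equation}\label{eq:gauss}
\rd^je_j=\Im(f\cdot\overline g).
\end{equation}
The conserved energy is
\[
\mathcal E[A,\phi]=\frac12\int_{\bbR^d}\sum_{\mu<\nu}|F_{\mu\nu}|^2+\sum_\mu|\covD_\mu\phi|^2\,\ud x .
\]
The scaling $(A,\phi)\mapsto\lmb^{-1}(A,\phi)(\lmb^{-1}t,\lmb^{-1}x)$ preserves \eqref{eq:MKG} and multiplies $\mathcal E$ by $\lmb^{d-4}$. The system is thus energy critical for $d=4$ and supercritical for $d\geq5$.

\subsection{Statement of the main theorem}\label{subsec:result}
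Oh and Tataru \cite{OT} proved that for $d=4$ and $N=1$ every finite energy data set gives rise to a global solution which scatters. The last step of their proof is a rigidity theorem, which says that there is no nontrivial stationary or self-similar solution. We show that both rigidity and global regularity fail one dimension higher when $N$ is large.

\begin{theorem}[Main Theorem]\label{thm:main}
There exists $N_0$ with the following property. For all $d\geq5$, $N\geq N_0$ and $E>0$, there is an initial data set $(a,e,f,g)\in C_c^\infty(\bbR^d)$ for \eqref{eq:MKG}, with $\rd^ja_j=0$ and energy at most $E$, which does not admit a smooth solution on $[0,\infty)\times\bbR^d$ in any gauge.
\end{theorem}

This is a consequence of the following more precise result.

\begin{theorem}[Self-similar solutions]\label{thm:ss}
Let $n\geq1$, let $m$ be an integer which is sufficiently large depending on $n$, and let $d=5$, $N=2m+2$. There exist $0<\gmm\leq m^{-n}$, $\nu>0$ and smooth maps $\mathbf A$, $\Phi^\pm$ from $\{\xi\in\bbR^5:|\xi|<2\}$ to $\bbR^5$ and $\bbC^{m+1}$, respectively, such that
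\[
A_0=0,\qquad A_j=\frac{\mathbf A_j(\xi)}{-t},\qquad
\phi=\frac1{-t}\Big((-t)^{i\nu}\Phi^+(\xi),\,(-t)^{-i\nu}\Phi^-(\xi)\Big),\qquad \xi=\frac x{-t},
\]
solves \eqref{eq:MKG} in the region $\{|x|<-2t\}$. Moreover, $\gmm\nu=(\frac13+o(1))m$ as $m\to\infty$, and there is $c>0$ such that for all $t<0$
\begin{equation}\label{eq:rate}
\sup_{|x|\leq2\gmm|t|}|\phi(t,x)|\geq\frac c{|t|},\qquad \sup_{|x|\leq2\gmm|t|}|F(t,x)|\geq\frac c{t^2}.
\end{equation}
\end{theorem}

\begin{remark}
The solution is smooth in a neighborhood of the backward light cone $\{|x|=-t\}$, away from the tip. This is the essential point, since even the linear wave equation has self-similar solutions with a singularity on the cone. The energy inside the cone is a constant multiple of $|t|$, so no energy concentrates at the tip.
\end{remark}

\begin{remark}\label{rem:scope}
We do not compute $N_0$, and the proof does not cover small $N$. In particular, it leaves open whether \eqref{eq:MKG} with $d=5$ and $N=1$ can blow up. In the other direction, global regularity holds for $d=3$ and all $N$ by \cite{EM}. For $d=4$ the theorem of \cite{OT} is stated for $N=1$; we expect its proof to apply to all $N$, but make no use of this. Theorem~\ref{thm:main} shows that no argument for global regularity which is insensitive to $N$ can reach any dimension above four.
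\end{remark}

\subsection{A brief history and broader context}\label{subsec:history}
We discuss first what is known about the regularity problem, and then the earlier ideas which enter the construction.

\medskip
{\em 1. Global regularity.} In dimension $d=3$, smooth solutions are global by Eardley--Moncrief \cite{EM}, and finite energy solutions by Klainerman--Machedon \cite{KM}. Data which are small in the critical Sobolev space were treated by Rodnianski--Tao \cite{RT} for $d\geq6$ and by Krieger--Sterbenz--Tataru \cite{KST} for $d=4$. The large data problem for $d=4$ was solved in \cite{OT}, and independently by Krieger--L\"uhrmann \cite{KL}.

\medskip
{\em 2. Non-abelian gauge fields.} The Yang--Mills equation on $\bbR^{1+5}$ has smooth self-similar solutions \cite{CST,Bi}. They solve an ordinary differential equation whose nonlinearity comes from the commutator in the curvature, and they have no abelian counterpart.

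\medskip
{\em 3. Defocusing wave equations.} Tao \cite{Tao} proved blow-up for supercritical defocusing wave systems with many components and a specially designed potential. After the work of Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} on the Schr\"odinger equation, blow-up for the pure power wave equation was established in \cite{SWZ1,BC} for complex solutions and in \cite{CIP,SWZ2} for real ones. The result closest to ours is the computer-assisted theorem of Cadiot--Ionescu--Palasek \cite{CIP} for $\Box v=v^3$ on $\bbR^{1+9}$. Indeed, $\phi=v$ and $A=v\,\ud x^{10}$ then form a singular solution of \eqref{eq:MKG} with $d=10$ and $N=1$. We are not aware of a published example in a lower dimension, for any $N$.

\medskip
{\em 4. Slow self-similar collapse.} For the slightly mass supercritical focusing Schr\"odinger equation, self-similar profiles bifurcate from the ground state, and the speed of collapse is determined by an exponentially small radiation term; see \cite{MRS,BMR}. We borrow this balance. Here, however, no ground state is available and the dimension cannot be varied. The small parameter comes instead from a large angular momentum.

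\medskip
{\em 5. Rings and multiplets.} The use of a multiplet of scalar fields to retain a non-abelian rotational symmetry is familiar from boson stars \cite{HKKL,Al}. Waves trapped by the field which they generate appear in \cite{FLS}, and current-carrying rings in the theory of vortons \cite{RV}; both settings involve a potential. Concentration on spheres for elliptic equations was studied in \cite{AMN}. The cross section of our ring is the ground state of the planar logarithmic Choquard equation. Its nondegeneracy is due to Bonheure--Cingolani--Van Schaftingen \cite{BCV}, and was used to construct concentrating solutions in \cite{BCS}.

\section{Overview of the proof}\label{sec:overview}

\subsection{The construction}
The discussion in this subsection is heuristic. Write $x=(\zeta,z)\in\bbC^2\times\bbR$ and $r=|\zeta|$.

\subsubsection*{A neutral current}
Let $K$ be the vector field generating the Hopf rotation of $\bbC^2$. We take $A=b(t,r,z)K$, and let $\phi$ consist of two multiplets with the same angular momentum $m$ along $K$ and opposite frequencies. Their charges cancel and their currents add. Each multiplet then solves a wave equation with the potential $\psi^2$, to leading order in $m$, where $\psi=m/r-rb$.

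\subsubsection*{A magnetic ring}
Suppose that the current is concentrated on the sphere $\{r=1,\,z=0\}$. This sphere has codimension two, so the field $b$ has a logarithmic peak on it. The peak is a well of $\psi^2$, which in turn confines $\phi$. If the height of the peak is $\theta m$, then the slowly varying part of $\psi$ near the sphere is $m/r-\theta m\,r^{-3/2}$. The radial force therefore vanishes when $\theta=2/3$. This equilibrium has no analogue for $d=4$. It exists because, at fixed flux, magnetic energy in $\bbR^5$ decreases under contraction.

\subsubsection*{Evaporation}
The potential $\psi^2$ tends to zero at infinity, so the ring is only metastable and $\phi$ leaks out of the well. A ring of radius $R$ has energy proportional to $R$, whereas the radiated power is scale invariant. Hence $R$ should decrease at a constant, very small, speed $\gmm$. This is self-similar collapse.

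\subsubsection*{The fixed point argument}
We normalize the ring to have radius one, so that the light cone lies at distance $T=1/\gmm$. The profile equations are solved first up to two Lagrange multipliers: a real number $\tau$ for the radial force, and a complex number $\lmb$ for the frequency and the rate of loss. The multipliers are removed by varying $\theta$, the frequency and $\gmm$. We never compute the tunneling rate. Instead, all estimates are made uniform as $\gmm\to0$, and the absence of embedded eigenvalues shows that the rate is positive. Losses by fixed powers of $m$ are harmless throughout.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} contains the symmetry reduction, the function spaces and the two results which we quote. In Section~\ref{sec:free} we invert the free self-similar wave operator across the light cone. The ring is constructed in Section~\ref{sec:ring}, and the wave operator in its field is inverted in Section~\ref{sec:lin}. Section~\ref{sec:proof} carries out the fixed point argument and proves Theorems~\ref{thm:ss} and~\ref{thm:main}.

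\section{Preliminaries}\label{sec:prelim}

\subsection{Notation for constants and asymptotics}
Implicit constants in $\aleq$, $\approx$ and $O(\cdot)$ are independent of $m$ and of all other parameters unless indicated. By $m^C$ we mean a power of $m$ with an absolute exponent, which may change from line to line. The symbols $o(1)$ and $O(m^{-\infty})$ refer to the limit $m\to\infty$ and are uniform in the other parameters. We put $\Lambda=\log m$ and $(u,v)=\int_{\bbR^5}u\cdot\overline v\,\ud x$. Sobolev norms are defined with full derivative tensors, so they are rotation invariant. In any dimension, $\eta$ is a smooth radial cutoff with $0\leq\eta\leq1$, equal to $1$ on $B_1$ and supported in $B_2$, and $\eta_R=\eta(\cdot/R)$.

\subsection{Symmetry reduction}
Let $K=(-i\zeta,0)$, viewed as a vector field or as a 1-form on $\bbR^5$, and let
\[
Y(\zeta)=\Big(\tbinom mj^{1/2}\zeta_1^j\zeta_2^{m-j}\Big)_{j=0}^m\in\bbC^{m+1}.
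\]
The components of $Y$ are harmonic, and $Y(\zeta)\cdot\overline{Y(\zeta')}=(\zeta\cdot\overline{\zeta'})^m$. Hence
\begin{equation}\label{eq:Y}
|K|=r,\qquad |Y|=r^m,\qquad K\cdot\nb Y=-imY,\qquad \Im(Y\cdot\overline{\nb Y})=mr^{2m-2}K .
\end{equation}
We work in the classes
\[
\calU=\{u=w(r,z)Y(\zeta):w\text{ complex}\},\qquad \calA=\{A=b(r,z)K:b\text{ real}\},
\]
where $w$ and $b$ are even in $z$. The first consists of the $\mathrm U(2)$-equivariant maps which are even in $z$. The second consists of the $\mathrm U(2)$-invariant vector fields which are even in $z$ and are reversed by $\zeta\mapsto\overline\zeta$. Both are therefore preserved by scalar linear operators which commute with $\mathrm O(5)$ and, in the case of $\calA$, are real. For $u=wY$ we put $u^\dagger=\overline wY$, that is, $u^\dagger(\zeta,z)=\overline{u(\overline\zeta,z)}$. Define
\[
U[A]=2mb-|A|^2,\qquad J[A,u]=|u|^2(mr^{-2}K-A).
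\]
By \eqref{eq:Y}, the apparently singular terms may also be written as
\begin{equation}\label{eq:forms}
mb\,u=iA\cdot\nb u,\qquad m|u|^2r^{-2}K=\tfrac12\Im\big(u\cdot\overline{\nb u}+u^\dagger\cdot\overline{\nb u^\dagger}\big).
\end{equation}

\begin{lemma}\label{lem:reduction}
If $A(t)\in\calA$ and $u(t)\in\calU$ are smooth and satisfy $-\Box u=U[A]u$ and $-\Box A=J[A,u]$, then $A$, with $A_0=0$, and $\phi=2^{-1/2}(u,u^\dagger)$ solve \eqref{eq:MKG}.
\end{lemma}
\begin{proof}
Since $\operatorname{div}A=0$, we have $\rd^\mu F_{\nu\mu}=-\Box A_\nu$ and $\covD^\mu\covD_\mu=\Box+U[A]$ on $\calU$. The resulting equation for $w$ has real coefficients, so $u^\dagger$ is a solution as well. The terms $\Im(w\,\rd_\nu\overline w)$ in the currents of $u$ and $u^\dagger$ cancel. Hence the charge density vanishes, and the spatial current is $J[A,u]$.
\end{proof}

Given $\gmm>0$ and $\omg\geq0$, we always write $T=1/\gmm$, and we put
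\begin{equation}\label{eq:L}
L_{\gmm,\omg}=-\Delta+\big(\gmm(x\cdot\nb+2)-i\omg\big)\big(\gmm(x\cdot\nb+1)-i\omg\big).
\end{equation}
This operator is defined so that
\[
-\Box\Big[\Big(\frac{-t}T\Big)^{-1+i\omg T}u\Big(\frac{Tx}{-t}\Big)\Big]=\Big(\frac{-t}T\Big)^{-3+i\omg T}(L_{\gmm,\omg}u)\Big(\frac{Tx}{-t}\Big).
\]
It is elliptic in $B_T$, and $\rd B_T$ corresponds to the light cone. Our goal is to solve the \emph{profile equations}
\begin{equation}\label{eq:profile}
L_{\gmm,\omg}u=U[A]u,\qquad L_{\gmm,0}A=J[A,u]\qquad\text{in }B_{2T}.
\end{equation}

Near the ring we use the variable $p=(r,z)$ in the half-plane, and the unknowns
\[
\tilde u=r^{m+3/2}w,\qquad \beta=r^{5/2}b,\qquad \psi=\frac mr-rb=\frac mr-r^{-3/2}\beta .
\]
Then $\nrm u_{L^2}^2=2\pi^2\nrm{\tilde u}^2_{L^2(\ud p)}$, and a direct computation gives the following correspondences:
\begin{align}
-\Delta-U[A]\ \text{ acts on $\tilde u$ as }\ &-\Delta_p+\psi^2+(2m+\tfrac34)r^{-2},\label{eq:red1}\\
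-\Delta A=r^{-5/2}jK\ \text{ if and only if }\ &(-\Delta_p+\tfrac{15}4r^{-2})\beta=j,\label{eq:red2}\\
J[A,u]=r^{-5/2}j[A,u]K,\ \text{ where }\ &j[A,u]=r^{-3/2}\psi|\tilde u|^2.\label{eq:red3}
\end{align}
We put $p_0=(1,0)$, $D_s=\{|p-p_0|<s\}$ and $\chi_s=\eta_s(p-p_0)$. The same symbols denote the corresponding sets and functions on $\bbR^5$.

\subsection{Function spaces}
Let $R$ run over $1,2,4,\dots$, and put $S_1=B_2$ and $S_R=\{R/2<|x|<2R\}$ for $R\geq2$. With $[u](x)=\nrm u_{H^4(B_1(x))}$, define
\[
|u|_{\calX,R}=R^{3/2}\nrm{[u]}_{L^{10}(S_R)},\qquad |g|_{\calN,R}=R^{5/2}\nrm g_{H^3(S_R)} .
\]
For $q=1,\infty$, the norms of $\calX^q$ and $\calN^q$ are the $\ell^q$ norms of these sequences. They are modeled on solutions of size $|x|^{-2}$ and sources of size $|x|^{-5}$. Observe that
\begin{equation}\label{eq:embed}
|u|+|\nb u|\aleq\brk x^{-3/2}\nrm u_{\calX^\infty},\qquad \nrm g_{L^1}+\nrm{\brk x^{5/2}g}_{H^3}\aleq\nrm g_{\calN^1}.
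\end{equation}

\begin{lemma}\label{lem:product}
For $A=bK$ and $\tilde A$ in $\calA$, and $u\in\calU$, we have
\begin{align*}
\nrm{bu}_{\calN^1}+\nrm{(A\cdot\tilde A)u}_{\calN^1}&\aleq\nrm A_{\calX^1}(1+\nrm{\tilde A}_{\calX^\infty})\nrm u_{\calX^\infty},\\
\nrm{J[A,u]}_{\calN^\infty}&\aleq m(1+\nrm A_{\calX^\infty})\nrm u_{\calX^\infty}^2 .
\end{align*}
\end{lemma}
\begin{proof}
The space $H^3(B_1(x))$ is an algebra, and $[u^\dagger]=[u]$ by symmetry. For $r\leq2$ we use \eqref{eq:forms}. For $r\geq2$ we use $b=A\cdot r^{-2}K$ and the fact that all derivatives of $r^{-2}K$ are $O(r^{-1})$. In both cases
\[
\nrm{bu}_{H^3(B_1(x))}\aleq\brk r^{-1}[A][u],\qquad \nrm{|u|^2r^{-2}K}_{H^3(B_1(x))}\aleq\brk r^{-1}[u]^2 .
\]
We take the $L^2(S_R)$ norm in $x$ and apply H\"older's inequality with $\nrm{\brk r^{-1}}_{L^{10/3}(S_R)}\aleq R^{1/2}$. For the cubic terms we use $\nrm1_{L^5(S_R)}\aleq R$ instead.
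\end{proof}

In our symmetry class the nonlinearity does not in fact lose a derivative.

\begin{lemma}\label{lem:noloss}
Let $k\geq4$, and let $B$ be a ball centered at the origin. If $A\in\calA$ and $u\in\calU$ belong to $H^k_{\rm loc}(B)$, then so do $U[A]u$ and $J[A,u]$.
\end{lemma}
\begin{proof}
Let $x_1=\Re\zeta_1$. Up to sign, $x_1b$ is a component of $A$, and it is odd in $x_1$. Hence $b=\int_0^1(\rd_1(x_1b))(sx_1,x_2,\dots)\,\ud s$ lies in the algebra $H^{k-1}_{\rm loc}$. Since $K\cdot\nb u=-imu$,
\[
\rd_l(A\cdot\nb u)=\rd_lA\cdot\nb u-b\big(im\,\rd_lu+\rd_lK\cdot\nb u\big)\in H^{k-1}_{\rm loc},
\]
so that $bu\in H^k_{\rm loc}$. The field $|u|^2r^{-2}K$ is divergence free. By \eqref{eq:forms}, its curl is a sum of products of first derivatives of $u$ and $u^\dagger$, and thus lies in $H^{k-1}_{\rm loc}$. So this field belongs to $H^k_{\rm loc}$. The cubic terms are clear.
\end{proof}

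\subsection{Results from the literature}
The first result describes the cross section of the ring. Existence and uniqueness are due to \cite{CSV,CW}, and the remaining statements to \cite{BCV}.

\begin{theorem}\label{thm:Q}
There is a positive, radial, strictly decreasing solution $Q$ of
\[
-\Delta Q+Q+\tfrac1{2\pi}(\log|\cdot|*Q^2)Q=0\qquad\text{on }\bbR^2,
\]
which decays faster than any exponential. The kernel of the self-adjoint operator
\[
\mathbf Lv=-\Delta v+v+\tfrac1{2\pi}(\log|\cdot|*Q^2)v+\tfrac1\pi Q\,\log|\cdot|*(Qv)
\]
on $L^2(\bbR^2)$ is spanned by $\rd_1Q$ and $\rd_2Q$.
\end{theorem}

By elliptic regularity $Q$ is a Schwartz function. We put $M=\int Q^2$ and $\varrho_*=Q^2/M$.

For $\Im k\geq0$, let $\calR_k$ denote convolution on $\bbR^5$ with
\begin{equation}\label{eq:helm}
\Gamma_k(h)=\frac{e^{ik|h|}}{8\pi^2}\Big(\frac1{|h|^3}-\frac{ik}{|h|^2}\Big).
\end{equation}
This is $(-\Delta-k^2)^{-1}$ if $\Im k>0$, and the outgoing resolvent if $k>0$. Part (1) of the next theorem is due to Agmon \cite[Sections 3 and 4]{Ag}, and part (2) to Kato \cite{Ka}; see also \cite[Theorem XIII.58]{RS}.

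\begin{theorem}\label{thm:AK}
Let $\omg>0$.
\begin{enumerate}
\item If $\brk xg\in L^2$, then $\Im(\calR_\omg g,g)\geq0$. If equality holds, then $\calR_\omg g\in L^2$.
\item If $U$ is real and bounded with $|x|U(x)\to0$ as $|x|\to\infty$, then every $L^2$ solution of $-\Delta u-Uu=\omg^2u$ vanishes.
\end{enumerate}
\end{theorem}

\section{The free self-similar wave equation}\label{sec:free}

In this section we construct a right inverse of $L_{\gmm,\omg}$ which preserves smoothness across the light cone. It obeys bounds independent of $\gmm$, and it converges to the outgoing resolvent as $\gmm\to0$.

\begin{proposition}\label{prop:free}
Let $0<\gmm\leq10^{-4}$ and $0\leq\omg\leq m$. There is a linear operator $\calR_{\gmm,\omg}$, which commutes with $\mathrm O(5)$ and is real if $\omg=0$, such that $\calR_{\gmm,\omg}g$ is supported in $\overline B_{4T}$ and
\[
L_{\gmm,\omg}\calR_{\gmm,\omg}g=g\qquad\text{in }B_{2T}.
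\]
Moreover, the following statements hold.
\begin{enumerate}
\item If $g$ is supported in $S_{R'}$, then
\begin{equation}\label{eq:shell}
|\calR_{\gmm,\omg}g|_{\calX,R}\aleq m^C\min\{1,(R/R')^{3/2}\}\,|g|_{\calN,R'} .
\end{equation}
The same bound holds for $\calR_k$ with $|k|\leq2m$. In particular, these operators map $\calN^1$ to $\calX^\infty$ with norm $\aleq m^C$.
\item We have $\nrm{\calR_{\gmm,0}g}_{\calX^1}\aleq\nrm g_{\calN^\infty}$.
\item If $g$ is supported in $S_{R'}$, with $R,R'\leq T^{1/4}$, and $|k-\omg|\leq\gmm$, $\Im k\geq0$, then
\begin{equation}\label{eq:compare}
|(\calR_{\gmm,\omg}-\calR_k)g|_{\calX,R}\aleq m^C\gmm^{1/2}|g|_{\calN,R'} .
\end{equation}
\item For $j\geq3$, $\calR_{\gmm,\omg}$ maps $H^j$ to $H^{j+1}$. If $\gmm_i\to\gmm>0$, $\omg_i\to\omg$ and $g_i\rightharpoonup g$ in $H^3$ with supports in a fixed ball, then $\calR_{\gmm_i,\omg_i}g_i\rightharpoonup\calR_{\gmm,\omg}g$ in $H^4$.
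\end{enumerate}
\end{proposition}

\begin{proof}
We use Duhamel's formula for sources near the light cone, and an explicit kernel for sources away from it.

\pfstep{Step 1} For $g\in H^3$, put
\[
\mathcal Dg=\int_T^\infty\frac{\sin((s-T)|D|)}{|D|}\Big[\Big(\frac sT\Big)^{-3+i\omg T}g\Big(\frac{T\,\cdot}s\Big)\Big]\ud s .
\]
This is the value at $t=-T$ of the retarded solution of the wave equation whose source is the self-similar extension of $g$. The $\dot H^j$ norm of the bracket is $(s/T)^{-1/2-j}\nrm g_{\dot H^j}$. Hence the integral converges, and
\begin{equation}\label{eq:duhamel}
\nrm{\mathcal Dg}_{\dot H^{j+1}}\aleq T\nrm g_{\dot H^j},\qquad j\geq1,
\end{equation}
uniformly in $\omg$. The retarded solution is self-similar, so $L_{\gmm,\omg}\mathcal Dg=g$ on $\bbR^5$. Since $\dot H^2\subset L^{10}$, we also have
\begin{equation}\label{eq:far}
\nrm{[\mathcal Dg]}_{L^{10}}\aleq\nrm{\mathcal Dg}_{L^{10}}+\nrm{\nb^2\mathcal Dg}_{H^2}\aleq T\nrm g_{H^3}.
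\end{equation}

\pfstep{Step 2} Now let $g$ be supported in $\overline B_{T/2}$. Inside the cone, put $\rho=(t^2-|x|^2)^{1/2}$ and $\mathfrak k=1+i\omg T$. For a function $v$ on the hyperbolic space $\mathbb H^5=\{\rho=1\}$,
\[
-\Box(\rho^{\mathfrak k-2}v)=\rho^{\mathfrak k-4}(-\Delta_{\mathbb H^5}-4+\mathfrak k^2)v .
\]
In terms of the hyperbolic distance $\varsigma$, a fundamental solution of the last operator is
\[
\frac{e^{\mathfrak k\varsigma}(\coth\varsigma-\mathfrak k)}{8\pi^2\sinh^2\varsigma}.
\]
We transfer it to the slice $t=-T$. For two points $x=x'+h$ and $x'$ of this slice, put
\[
P=1-\gmm^2x\cdot x',\qquad \sfd^2=|h|^2-\gmm^2|h\wedge x'|^2,\qquad \Theta=\frac{P+\gmm\sfd}{1-\gmm^2|x'|^2}=1+\frac{\gmm\sfd-\gmm^2h\cdot x'}{1-\gmm^2|x'|^2}.
\]
Then $\rho\rho'\cosh\varsigma=T^2P$ and $\rho\rho'\sinh\varsigma=T\sfd$, and the hyperbolic volume element is $T\rho'^{-6}\ud x'$. The powers of $\rho$ cancel, and we find that
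\begin{equation}\label{eq:kernel}
\mathcal Kg(x)=\int\Gamma(x',x-x')g(x')\,\ud x',\qquad \Gamma(x',h)=\frac{\Theta^{1+i\omg T}}{8\pi^2}\Big(\frac P{\sfd^3}-\frac{\gmm+i\omg}{\sfd^2}\Big),
\end{equation}
solves $L_{\gmm,\omg}\mathcal Kg=g$ in $B_T$.

For $|x'|\leq T/2$ we have $\sfd\approx|h|$ and $\gmm^2\sfd^2-P^2=(\gmm^2|x|^2-1)(1-\gmm^2|x'|^2)$. Hence $\Theta>0$ for all $x$, and by compactness $\Theta\approx1$ for $|x|\leq5T$. The kernel is therefore real analytic in $x\neq x'$, and so $L_{\gmm,\omg}\mathcal Kg=g$ also holds outside $B_T$. In the region $|x'|\leq T/2$, $|x|\leq5T$, all the derivatives $\rd_{x'}^\alpha\rd_h^{\alpha'}(\omg T\log\Theta)$ with $|\alpha'|\leq1$ and $\alpha+\alpha'\neq0$ are $O_\alpha(\omg)$. It follows that, for $|\alpha|\leq3$ and $|\alpha'|\leq1$,
\begin{equation}\label{eq:kernel-bd}
|\rd_{x'}^\alpha\rd_h^{\alpha'}\Gamma|\aleq m^C\big(|h|^{-3-|\alpha'|}+|h|^{-2}\big).
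\end{equation}
If $\omg=0$, the right-hand side can be replaced by $|h|^{-3-|\alpha'|}$.

Integration by parts gives $\rd_x\mathcal Kg=\int\Gamma\,\rd g+\int(\rd_{x'}\Gamma)g$. We use this identity three times, and let the fourth derivative fall on the kernel. Since $|h|^{-4}$ is locally integrable, Young's inequality yields
\[
[\mathcal Kg](x)\aleq m^C\int\brk{x-x'}^{-2}\nrm g_{H^3(B_1(x'))}\,\ud x',\qquad |x|\leq 4T+1.
\]
If $\omg=0$, we may replace $m^C\brk{x-x'}^{-2}$ by $\brk{x-x'}^{-9/4}$. When $g$ is supported in $S_{R'}$, the Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:near}
[\mathcal Kg](x)\aleq m^C(\brk x+R')^{-2}|g|_{\calN,R'},\qquad [\mathcal Kg](x)\aleq(\brk x+R')^{-9/4}|g|_{\calN,R'}\ \text{ if }\omg=0 .
\end{equation}
The kernel $\Gamma_k$ obeys \eqref{eq:kernel-bd} on all of $\bbR^5$, so the first bound also holds for $\calR_k$.

\pfstep{Step 3} Define
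\[
\calR_{\gmm,\omg}g=\eta_{2T}\big(\mathcal K(\eta_{T/4}g)+\mathcal D((1-\eta_{T/4})g)\big),
\]
and let $g$ be supported in $S_{R'}$. By \eqref{eq:near}, the first term contributes at most $m^CR^2(R+R')^{-2}|g|_{\calN,R'}$ to $|\calR_{\gmm,\omg}g|_{\calX,R}$. The second term is present only if $R\aleq T\aleq R'$. By \eqref{eq:far}, it then contributes at most $(R/R')^{3/2}|g|_{\calN,R'}$. This proves (1). For (2), we decompose $g$ by a smooth dyadic partition of unity, and note that
\[
\sum_{R,R'}R^2(R+R')^{-9/4}+\sum_{R\aleq T\aleq R'}(R/R')^{3/2}\aleq1 .
\]

In the setting of (3), only $\mathcal K$ appears, the cutoffs play no role, and $|x'|+|h|\aleq T^{1/4}$. In this region
\[
\Theta,\ P,\ \sfd/|h|=1+O(\gmm^{3/4}),\qquad \omg T\log\Theta=\omg|h|+O(\omg\gmm^{1/2}),
\]
with the corresponding bounds for derivatives. Hence $\Gamma-\Gamma_k$ obeys \eqref{eq:kernel-bd} with an additional factor $\gmm^{1/2}$, and \eqref{eq:compare} follows as in Step 2. The first part of (4) follows from \eqref{eq:duhamel}, and from Step 2 with more integrations by parts. The second part follows from the formulas for $\mathcal D$ and $\mathcal K$ by dominated convergence.
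\end{proof}

\section{The magnetic ring}\label{sec:ring}

Here we construct a family of approximate static solutions concentrated near $p_0$. We describe the results first, and prove them in Sections~\ref{subsec:planar}--\ref{subsec:force}.

We begin with the limiting problem for the cross section. Let $\calY$ be the space of real functions on $\bbR^2$ which are even in $y_2$, with norm $\nrm\varrho_\calY=\nrm{\brk y^3\varrho}_{H^3}$. Put
\[
\calY_0=\Big\{\sigma\in\calY:\int\sigma=0\Big\},\qquad \calY_{00}=\Big\{\sigma\in\calY_0:\int y_1\sigma=0\Big\},\qquad W[\varrho]=\frac M{2\pi}\log|\cdot|*\varrho .
\]
Since $|\varrho|\aleq\brk y^{-3}\nrm\varrho_\calY$, we have
\begin{equation}\label{eq:log}
\log|\cdot|*\varrho=\Big(\int\varrho\Big)\log\brk y+O(\nrm\varrho_\calY),\qquad \nrm{\nb\log|\cdot|*\varrho}_{W^{1,\infty}}\aleq\nrm\varrho_\calY .
\end{equation}
Let $\kappa(y)=y_1\eta(y)$. For $X=(\sigma,\tau)\in\calY_{00}\times\bbR$, we put
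\[
\varrho=\varrho_*+\sigma,\qquad H_\infty=-\Delta_y+W[\varrho]+\tau\kappa .
\]
The potential tends to $+\infty$, so $H_\infty$ has compact resolvent and a unique positive ground state $q_\infty$ with $\int q_\infty^2=1$. Define $\calT(X)=q_\infty^2-\varrho_*$. For $X=0$ we have $q_\infty=Q/\sqrt M$, so $\calT(0)=0$.

\begin{lemma}\label{lem:planar}
The map $\calT$ is smooth from a neighborhood of $0$ to $\calY_0$, and
\[
\calL:\calY_{00}\times\bbR\to\calY_0,\qquad \calL X=\sigma-D\calT(0)X,
\]
is an isomorphism.
\end{lemma}

Since $Q$ is radially decreasing, $\int\rd_1\kappa\,Q^2>0$. We fix $\delta\in(0,1)$ so small that, for $\nrm X\leq\delta$,
\begin{equation}\label{eq:delta}
\nrm{\calL^{-1}(\calT(X)-D\calT(0)X)}\leq\frac\delta2,\qquad \int\rd_1\kappa\,q_\infty^2\gtrsim1,
\end{equation}
and the gap between the first two eigenvalues of $H_\infty$ is $\gtrsim1$.

We now place this cross section on the sphere. For $\theta\in[\frac12,\frac34]$, define the total current $I$, the width $\ell$ and the variable $y$ by
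\begin{equation}\label{eq:Il}
I=\frac{2\pi\theta m}\Lambda,\qquad 2(1-\theta)mI\ell^2=M,\qquad p=p_0+\ell y .
\end{equation}
Thus $\ell\approx\Lambda^{1/2}/m$ and $\log(1/\ell)=(1+o(1))\Lambda$. Let $s<1/40$ be a small absolute constant, to be chosen in Section~\ref{subsec:ring}. For $\nrm X\leq\delta$, put
\[
j^\circ=I\ell^{-2}\chi_{2s}\,\varrho(y),\qquad A^\circ=(-\Delta)^{-1}(r^{-5/2}j^\circ K),\qquad U^\circ=U[A^\circ],\qquad V_\tau=\tau\ell^{-2}\kappa(y),
\]
and let $b^\circ,\beta^\circ,\psi^\circ$ be the functions associated with $A^\circ$. Consider the Dirichlet realization on $D_{10s}$ of
\[
H=-\Delta_p+(\psi^\circ)^2+(2m+\tfrac34)r^{-2}+V_\tau,
\]
and let $E^\circ$ be its lowest eigenvalue. We define $u^\circ\in\calU$ by requiring that $\nrm{u^\circ}_{L^2}=1$ and that $\tilde u^\circ$ be $\chi_{s/2}$ times a positive ground state of $H$. Then $u^\circ$ is supported in $D_s$.

\begin{proposition}\label{prop:ring}
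For large $m$, the following statements hold uniformly for $\theta\in[\frac12,\frac34]$ and $\nrm X\leq\delta$.
\begin{enumerate}
\item We have $|U^\circ|+|V_\tau|\aleq m^2$. The $H^5(B_2)$ norms of $A^\circ$, $U^\circ$, $V_\tau$ and $u^\circ$ are $\aleq m^C$. Outside $D_{5s}$,
\[
|\rd^\alpha A^\circ|\aleq_\alpha m\brk x^{-4-|\alpha|},\qquad |\rd^\alpha U^\circ|\aleq_\alpha m^2\Lambda^{-1}\brk x^{-5-|\alpha|}.
\]
\item We have $E^\circ=((1-\theta)^2+o(1))m^2$, and the other eigenvalues of $H$ are at least $E^\circ+2$. On $D_{10s}\setminus D_{5s}$, we have $(\psi^\circ)^2-E^\circ\geq m^2/4$.
\item The function $u^\circ$ differs from the normalized ground state by $O(m^{-\infty})$ in $L^2$, and
\[
\nrm{(-\Delta-U^\circ+V_\tau-E^\circ)u^\circ}_{H^3}=O(m^{-\infty}).
\]
\item We have $\int j[A^\circ,u^\circ]\,\ud p\approx m$ and
\[
\frac{\ell^2\,j[A^\circ,u^\circ](p_0+\ell\,\cdot)}{\int j[A^\circ,u^\circ]\,\ud p}=\varrho_*+\calT(X)+o(1)\qquad\text{in }\calY .
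\]
\item For fixed $m$, if $\theta$ converges and $X$ converges weakly, then $E^\circ$ converges and $A^\circ,u^\circ$ converge weakly in $H^5_{\rm loc}$ to the objects defined by the limit.
\end{enumerate}
\end{proposition}

The parameter $\tau$ is an artificial radial force. The next lemma determines its sign when the current is nearly the one produced by a multiple of $u^\circ$.

\begin{lemma}\label{lem:force}
If $\nrm{j^\circ-c^2j[A^\circ,u^\circ]}_{L^2(\ud p)}\leq1$ for some $c>0$, then $\tau$ is a positive multiple of $2-3\theta+o(1)$.
\end{lemma}

\subsection{The planar problem and proof of Lemma~\ref{lem:planar}}\label{subsec:planar}
Suppose that $(H_\infty-E)v=g$ with $E$ and $X$ bounded. We test the equation against $v$ times a truncation of $\brk y^{2k+2}$, and use that the potential tends to $+\infty$. Then we apply interior elliptic estimates on unit balls. This gives
\begin{equation}\label{eq:weighted}
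\nrm{\brk y^kv}_{H^4}\aleq_k\nrm v_{L^2}+\nrm{\brk y^{k+1}g}_{H^2}\qquad\text{for all }k\geq0.
\end{equation}
By \eqref{eq:log}, $X\mapsto W[\sigma]+\tau\kappa$ is a bounded linear map into $W^{2,\infty}$. Perturbation theory for a simple eigenvalue shows that $q_\infty$ depends smoothly on $X$ in $L^2$. By \eqref{eq:weighted}, it does so in $\brk y^{-k}H^4$ for each $k$. Hence $\calT$ is smooth with values in $\brk y^{-4}H^4$, whose even elements embed compactly in $\calY$. Since $\calY_{00}$ has codimension one in $\calY_0$, the operator $\calL$ is Fredholm of index zero.

Let $\calL(\sigma,\tau)=0$. Then $\sigma=2Qv/M$, where $v/\sqrt M$ is the variation of $q_\infty$. Differentiating the eigenvalue equation, we obtain, for some $E'\in\bbR$,
\[
\mathbf Lv=(E'-\tau\kappa)Q,\qquad \int Qv=\int y_1Qv=0 .
\]
Pairing with $\rd_1Q$ gives $\tau\int\rd_1\kappa\,Q^2=0$, so $\tau=0$. Next, $Q_a=a^2Q(a\,\cdot)$ solves the equation of Theorem~\ref{thm:Q} with the term $Q$ replaced by $a^2(1+\frac M{2\pi}\log a)Q_a$. Therefore $S=2Q+y\cdot\nb Q$ satisfies
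\[
\mathbf LS=-\Big(2+\frac M{2\pi}\Big)Q,\qquad \int QS=M .
\]
Pairing the equation for $v$ with $S$ gives $E'=0$. By Theorem~\ref{thm:Q} and evenness in $y_2$, the function $v$ is a multiple of $\rd_1Q$. Since $\int y_1Qv=0$, it vanishes. \qed

\subsection{The trapped state and proof of Proposition~\ref{prop:ring}}\label{subsec:ring}
\mbox{}

\pfstep{Step 1} We first compute the magnetic field. Since $\Delta(bK)=(b_{rr}+\frac5rb_r+b_{zz})K$, the function $b^\circ$ is the Newtonian potential of $r^{-5/2}j^\circ$ in $\bbR^6\times\bbR$. This density is supported in $D_{4s}$ and has $L^1$ norm $\aleq I$. Hence $|\rd^\alpha b^\circ|\aleq I\brk x^{-5-|\alpha|}$ outside $D_{5s}$, which gives the decay estimates in (1).

By \eqref{eq:red2}, $\beta^\circ$ is obtained by integrating $j^\circ$ against a symmetric Green's function of $-\Delta_p+\frac{15}4r^{-2}$. On $D_{1/2}\times D_{1/2}$ this function has the form $-\frac1{2\pi}\log|p-p'|+\mathbf h(p,p')$. The Laplacian of $\mathbf h$ in either variable is bounded in $L^4$, so $\mathbf h$ and its gradient are bounded. Using the decay of $\varrho$ to remove the cutoff $\chi_{2s}$, we get
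\begin{equation}\label{eq:beta}
\beta^\circ=\frac{\theta m}\Lambda\Big(\log\frac1\ell-(\log|\cdot|*\varrho)(y)+2\pi\mathbf h(p,p_0)+o(1)\Big)\qquad\text{on }D_{1/2}.
\end{equation}
In particular $|\beta^\circ|\aleq m$, and so $\psi^\circ=m-\beta^\circ+O(m|p-p_0|)$. Put
\[
\psi_*=m-\frac{\theta m}\Lambda\Big(\log\frac1\ell+2\pi\mathbf h(p_0,p_0)\Big)=(1-\theta+o(1))m .
\]
Then
\begin{equation}\label{eq:psi}
\psi^\circ-\psi_*=\frac I{2\pi}\Big((\log|\cdot|*\varrho)(y)+O(\Lambda\ell|y|)+o(1)\Big),
\end{equation}
where the constant in $O(\cdot)$ does not depend on $s$. The function $|y|/\log(e+|y|)$ is increasing in $|y|$. So on $D_{10s}$ we have $\Lambda\ell|y|\leq20s\log(e+|y|)$ for large $m$. We now fix $s$ so small that \eqref{eq:log} and \eqref{eq:psi} give
\begin{equation}\label{eq:well}
\tfrac12\log\brk y-C\leq\frac{2\pi}I(\psi^\circ-\psi_*)\leq2\log\brk y+C\qquad\text{on }D_{10s}.
\end{equation}
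In particular, $\psi^\circ\approx m$ there. Finally, $-\Delta_y\beta^\circ=I\chi_{2s}\varrho-\frac{15}4\ell^2r^{-2}\beta^\circ$. Interior estimates on unit balls in $y$ therefore give
\begin{equation}\label{eq:psi-der}
\nrm{\nb_y\psi^\circ}_{H^4(B_1(y))}\aleq I\log(e+|y|)\qquad\text{on }D_{10s}.
\end{equation}
The bounds for $A^\circ$, $U^\circ$ and $V_\tau$ in (1) follow.

\pfstep{Step 2} In the variable $y$, we have $\ell^2(H-\psi_*^2-2m-\frac34)=-\Delta_y+W_m+\tau\kappa$ on $\{|y|<10s/\ell\}$, where
\[
W_m=\ell^2\big((\psi^\circ)^2-\psi_*^2+(2m+\tfrac34)(r^{-2}-1)\big).
\]
By \eqref{eq:Il} and \eqref{eq:psi}, $W_m-W[\varrho]=o(1)$ locally uniformly. By \eqref{eq:well}, $c\log\brk y-C\leq W_m\leq C\log(e+|y|)$ for an absolute constant $c>0$. By \eqref{eq:psi-der}, the local $H^4$ norms of $W_m$ grow at most like a power of $\log(e+|y|)$.

The potentials $W[\varrho]+\tau\kappa$ with $\nrm X\leq\delta$ form a compact family for locally uniform convergence. The min-max principle and the lower bound for $W_m$ therefore show that the first two eigenvalues of $-\Delta_y+W_m+\tau\kappa$ differ from those of $H_\infty$ by $o(1)$. They also show that the normalized positive ground state $q_m$ satisfies $q_m-q_\infty=o(1)$ in $L^2$. The proof of \eqref{eq:weighted} applies to $q_m$ and gives
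\begin{equation}\label{eq:qm}
\nrm{\brk y^kq_m}_{H^4(|y|<5s/\ell)}+\nrm{\brk y^kq_m}_{L^2}\aleq_k1\qquad\text{for all }k.
\end{equation}
By interpolation, $\chi_{s/2}q_m-q_\infty=o(1)$ in $\brk y^{-k}H^3$ for each $k$.

\pfstep{Step 3} We now return to the variable $p$. We have $E^\circ=\psi_*^2+2m+O(\ell^{-2})$ with $\ell^{-2}=o(m^2)$, and the spectral gap of $H$ is $\gtrsim\ell^{-2}$. On $D_{10s}\setminus D_{5s}$, Step 1 gives $\psi^\circ=m/r-O(I)\geq(\frac45-o(1))m$. This proves (2). Statement (3) follows from \eqref{eq:red1} and \eqref{eq:qm}, since $\chi_{s/2}=1$ for $|y|\leq s/(2\ell)$. Elliptic regularity then gives the $H^5$ bound for $u^\circ$.

By \eqref{eq:psi} and \eqref{eq:psi-der}, $r^{-3/2}\psi^\circ/\psi_*$ tends to $1$ in $H^4_{\rm loc}(\ud y)$, and its local norms grow at most polynomially in $y$. Together with \eqref{eq:red3} and Step 2, this proves (4). Statement (5) follows from Rellich's theorem and the simplicity of $E^\circ$. \qed

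\subsection{Balance of forces and proof of Lemma~\ref{lem:force}}\label{subsec:force}
Integrating the hypothesis and using Proposition~\ref{prop:ring}(4), we find that $c^2\approx I/m$. We pair the equation in Proposition~\ref{prop:ring}(3) with $\rd_r\tilde u^\circ$, and obtain
\[
\int\rd_r\big((\psi^\circ)^2+(2m+\tfrac34)r^{-2}+V_\tau\big)(\tilde u^\circ)^2\,\ud p=O(m^{-\infty}).
\]
Multiply this by $c^2$. The middle term contributes $O(I)$. In the first term we replace $c^2r^{-3/2}\psi^\circ(\tilde u^\circ)^2$ by $j^\circ$. The error is $O(m^{3/2})$, because $\nrm{\rd_r\psi^\circ}_{L^2(D_{4s})}\aleq m^{3/2}$. To see this, note that $\nrm{\nb\beta^\circ}_{L^2}^2\leq\int\beta^\circ j^\circ\aleq mI$ by \eqref{eq:red2}. Thus
\[
c^2\tau\ell^{-3}\int\rd_1\kappa(y)\,(\tilde u^\circ)^2\,\ud p=2\int\Big(mr^{-1/2}-\frac{3\beta^\circ}{2r}+\rd_r\beta^\circ\Big)j^\circ\,\ud p+o(mI).
\]
By \eqref{eq:beta} and the decay of $\varrho$,
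\[
\int r^{-1/2}j^\circ=(1+o(1))I,\qquad \int r^{-1}\beta^\circ j^\circ=(\theta+o(1))mI .
\]
In $\int\rd_r\beta^\circ\,j^\circ$ the contribution of the logarithm vanishes, since its gradient is an antisymmetric kernel. The contribution of $\mathbf h$ is $O(I^2)=o(mI)$. So the right-hand side equals $mI(2-3\theta+o(1))$. The integral on the left-hand side is positive, by \eqref{eq:delta} and the convergence of $q_m$. \qed

\section{The wave operator in the field of the ring}\label{sec:lin}

For $\omg^2$ close to $E^\circ$, the operator $L_{\gmm,\omg}-U^\circ+V_\tau$ nearly annihilates $u^\circ$. We remove this degeneracy by an absorbing term of rank one. Put
\[
\Pi v=(v,u^\circ)u^\circ,\qquad \calV=U^\circ-V_\tau+i\Pi .
\]
The goal of this section is the following result, in which the bound does not depend on $\gmm$.

\begin{proposition}\label{prop:lin}
There is an absolute constant $n_0$ such that, for large $m$, $0<\gmm\leq m^{-n_0}$ and $|\omg^2-E^\circ|\leq1$, the operator $1-\calV\calR_{\gmm,\omg}$ is invertible on $\calN^1\cap\calU$, and its inverse has norm $\aleq m^C$.
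\end{proposition}

We deduce it from an estimate for the Helmholtz equation. Let $k^2=\omg^2+i\gmm$ with $\Im k>0$. Since $\Im((\calV+k^2)v,v)\geq\gmm\nrm v_{L^2}^2$, the operator $-\Delta-\calV-k^2$ is invertible on $L^2\cap\calU$. We write $\nrm v_*=\nrm{\brk x^{-3/2}v}_{L^2}$ and $\nrm g^*=\nrm{\brk x^{3/2}g}_{L^2}$.

\begin{lemma}\label{lem:static}
If $v\in H^2\cap\calU$ and $(-\Delta-\calV-k^2)v=g$, then $\nrm v_*\aleq\nrm g^*$.
\end{lemma}

\begin{proof}
We estimate $v$ separately in the barrier, in the well and in the exterior.

\pfstep{Step 1} On the annulus $D_{10s}\setminus D_{5s}$ we have $\Pi v=0$, $V_\tau=0$ and $(\psi^\circ)^2-\omg^2\geq m^2/5$. Let $\Omega'\Subset\Omega$ be fixed subannuli. We test the equation, in the form \eqref{eq:red1}, against $\tilde v$ times the square of a cutoff, and take the real part. This gives
\[
\nrm{\nb v}_{L^2(\Omega')}+m\nrm v_{L^2(\Omega')}\aleq\nrm v_{L^2(\Omega)}+\nrm g^* .
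\]
Applying this twice, we obtain $\nrm v_{H^1(D_{8s}\setminus D_{7s})}\aleq m^{-1}\nrm v_*+\nrm g^*$. Let $\chi(p)$ be a cutoff, even in $z$, which equals $1$ on $D_{7s}$ and is supported in $D_{8s}$. Then $v_1=\chi v$ and $v_2=(1-\chi)v$ satisfy
\begin{equation}\label{eq:split}
(-\Delta-\calV-k^2)v_1=g_1,\qquad(-\Delta-U^\circ-k^2)v_2=g_2,\qquad \nrm{g_i}^*\aleq m^{-1}\nrm v_*+\nrm g^* .
\end{equation}

\pfstep{Step 2} Let $\Pi^\sharp$ be the orthogonal projection onto the ground state of $H$. By Proposition~\ref{prop:ring}(2), $H-k^2-i\Pi^\sharp$ is a normal operator whose eigenvalues have modulus at least $1$. By Proposition~\ref{prop:ring}(3), $\nrm{\Pi-\Pi^\sharp}=O(m^{-\infty})$. Hence $\nrm{v_1}_{L^2}\aleq\nrm{g_1}^*$.

\pfstep{Step 3} For $v_2$ we use the Morawetz multiplier $\mathcal M=\rd_{|x|}+2/|x|$, as in \cite{PV}. It is antisymmetric, and the real part of the pairing of the equation with $\mathcal Mv_2$ is
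\begin{equation}\label{eq:morawetz}
\int\frac{|\nb_{\!S}v_2|^2}{|x|}+\frac{2|v_2|^2}{|x|^3}+\frac12\rd_{|x|}U^\circ\,|v_2|^2\,\ud x=\Re(g_2+i\gmm v_2,\mathcal Mv_2),
\end{equation}
where $\nb_{\!S}$ is the angular gradient. Since $K$ is tangent to spheres and $K\cdot\nb v_2=-imv_2$, we have $|\nb_{\!S}v_2|\geq m|v_2|/|x|$. On the support of $v_2$, Proposition~\ref{prop:ring}(1) gives $|\nb U^\circ|\aleq m^2\Lambda^{-1}\brk x^{-6}$. So for large $m$ the left-hand side of \eqref{eq:morawetz} is at least $\frac12m^2\nrm{v_2}_*^2$.

For the right-hand side, note that $|\mathcal Mv_2|\aleq|\nb v_2|$. Testing the equation against $\brk x^{-3}v_2$ and against $v_2$ gives
\[
\nrm{\nb v_2}_*\aleq m\nrm{v_2}_*+\nrm{g_2}^*,\qquad \gmm\nrm{v_2}_{L^2}^2\leq\nrm{g_2}^*\nrm{v_2}_*,\qquad \gmm\nrm{\nb v_2}_{L^2}^2\aleq m^2\nrm{g_2}^*\nrm{v_2}_* .
\]
Hence $m^2\nrm{v_2}_*^2\aleq\nrm{g_2}^*(m\nrm{v_2}_*+\nrm{g_2}^*)$, and so $\nrm{v_2}_*\aleq\nrm{g_2}^*$. Together with Step 2 and \eqref{eq:split}, this gives $\nrm v_*\aleq m^{-1}\nrm v_*+\nrm g^*$. The lemma follows for large $m$.
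\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lin}]
By Proposition~\ref{prop:ring}(1) and H\"older's inequality,
\begin{equation}\label{eq:V}
|(U^\circ-V_\tau)v|_{\calN,R}\aleq m^CR^{-5/2}\nrm v_{H^3(S_R)}\aleq m^CR^{-2}|v|_{\calX,R}.
\end{equation}
The term $\Pi v$ is supported in $S_1$, and $\nrm{\Pi v}_{\calN^1}\aleq m^C\nrm v_{L^2(S_1)}$.

Let $g\in\calN^1\cap\calU$ and $v=(-\Delta-\calV-k^2)^{-1}g$. Lemma~\ref{lem:static} and interior elliptic estimates give $\nrm{\brk x^{-3/2}v}_{H^3}\aleq m^C\nrm g_{\calN^1}$. By the first inequality in \eqref{eq:V}, $\nrm{\calV v}_{\calN^1}\aleq m^C\nrm g_{\calN^1}$. Therefore
\[
(1-\calV\calR_k)^{-1}=1+\calV(-\Delta-\calV-k^2)^{-1}
\]
has norm $\aleq m^C$ on $\calN^1\cap\calU$.

It remains to compare $\calR_k$ with $\calR_{\gmm,\omg}$. By \eqref{eq:shell} and \eqref{eq:V}, both $\calV\calR_k$ and $\calV\calR_{\gmm,\omg}$ map the part of the source in $S_{R'}$ to the shell $S_R$ with norm $\aleq m^CR^{-1/2}R'^{-3/2}$. We use this when $\max\{R,R'\}>T^{1/4}$, and \eqref{eq:compare} otherwise. The result is
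\[
\nrm{\calV(\calR_{\gmm,\omg}-\calR_k)}_{\calN^1\to\calN^1}\aleq m^C\gmm^{1/8}.
\]
If $n_0$ is large, the proposition follows by a Neumann series.
\end{proof}

\section{Proof of finite time blow-up}\label{sec:proof}

We now prove Theorems~\ref{thm:ss} and~\ref{thm:main}. Let $\veps=m^{-n}$. Increasing $n$ if necessary, we may assume that $n\geq n_0$ and that each of the finitely many factors $m^C$ below is $o(\veps^{-0.01})$. We then take $m$ large depending on $n$. Finally we choose $\gmm_0\in(0,\veps)$. No estimate will depend on $\gmm_0$.

\subsection{The modified profile equations}
Let $\calZ$ be the set of all $(X,\theta,\gmm,\mu,A',u')$ such that
\begin{gather*}
\nrm X\leq\delta,\qquad \theta\in[\tfrac12,\tfrac34],\qquad \gmm\in[\gmm_0,\veps],\qquad \mu\in[-\veps^{0.8},\veps^{0.8}],\\
A'\in\calA,\quad \nrm{A'}_{\calX^1}\leq\veps^{0.9},\qquad u'\in\calU,\quad \nrm{u'}_{\calX^\infty}\leq\veps^{0.7},
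\end{gather*}
and $A'$, $u'$ are supported in $\overline B_{4/\gmm_0}$. This is a closed, bounded and convex subset of a separable Hilbert space, with the $H^4$ norm on the last two factors. It is thus compact and metrizable in the weak topology. To a point of $\calZ$ we associate
\begin{gather*}
A=A^\circ+A',\qquad u=u^\circ+u',\qquad \omg=(E^\circ+\mu)^{1/2},\qquad \lmb=i(u',u^\circ),\\
c^2=\frac I{\int\chi_sj[A,u]\,\ud p},\qquad \hat\varrho(y)=c^2I^{-1}\ell^2(\chi_sj[A,u])(p_0+\ell y),\\
G=-(L_{\gmm,\omg}-U^\circ+V_\tau)u^\circ+(U[A]-U^\circ)u .
\end{gather*}
We define a map on $\calZ$ by
\begin{equation}\label{eq:map}
\begin{aligned}
\hat X&=X-\calL^{-1}(\varrho-\hat\varrho),\\
\hat A'&=\calR_{\gmm,0}\big(c^2(1-\chi_s)J[A,u]-\eta_{2T}\,\gmm^2(x\cdot\nb+2)(x\cdot\nb+1)A^\circ\big),\\
\hat u'&=\calR_{\gmm,\omg}(1-\calV\calR_{\gmm,\omg})^{-1}G,\\
\hat\theta&=\mathsf P(\theta+\tau),\qquad \hat\gmm=\mathsf P(\gmm-\Im\lmb),\qquad \hat\mu=\mathsf P(\mu+\Re\lmb).
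\end{aligned}
\end{equation}
In the last line, $\mathsf P$ is the nearest point projection onto the interval of the parameter in question.

\begin{lemma}\label{lem:fixed}
The map \eqref{eq:map} has a fixed point in $\calZ$. At any fixed point, $j^\circ=c^2\chi_sj[A,u]$ and
\begin{equation}\label{eq:modified}
L_{\gmm,0}A=c^2J[A,u],\qquad(L_{\gmm,\omg}-U[A]+V_\tau)u=\lmb u^\circ\qquad\text{in }B_{2T}.
\end{equation}
Moreover,
\begin{equation}\label{eq:h}
u'=\calR_{\gmm,\omg}h,\qquad h=(U[A]-V_\tau)u+\lmb u^\circ-L_{\gmm,\omg}u^\circ,\qquad \nrm h_{\calN^1}\leq1 .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\calZ$ is mapped into itself. By Proposition~\ref{prop:ring}(1), $\nrm{A^\circ}_{\calX^1}+\nrm{u^\circ}_{\calX^\infty}\aleq m^C$. Hence
\begin{equation}\label{eq:j-diff}
\nrm{\chi_sj[A,u]-j[A^\circ,u^\circ]}_{H^3(\ud p)}\aleq m^C\veps^{0.7}.
\end{equation}
Passing to the norm of $\calY$ costs only a power of $\ell^{-1}$. So Proposition~\ref{prop:ring}(4) gives $c^2\approx\Lambda^{-1}$ and $\hat\varrho=\varrho_*+\calT(X)+o(1)$ in $\calY$. Since $\int\hat\varrho=1$, we have $\varrho-\hat\varrho\in\calY_0$. By \eqref{eq:delta},
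\[
\nrm{\hat X}=\nrm{\calL^{-1}(\calT(X)-D\calT(0)X)}+o(1)\leq\delta .
\]

Next, $(1-\chi_s)J[A,u]=(1-\chi_s)J[A,u']$, because $u^\circ$ is supported in $D_s$. The second term in the source of $\hat A'$ has size $m^C\gmm^2R$ on the shell $S_R$, and is present only for $R\aleq T$. By Lemma~\ref{lem:product} and Proposition~\ref{prop:free}(2),
\[
\nrm{\hat A'}_{\calX^1}\aleq m^C(\veps^{1.4}+\gmm),\qquad\text{so that}\quad \nrm{\hat A'}_{\calX^1}\leq\veps^{0.9}.
\]
Finally, \eqref{eq:L}, Proposition~\ref{prop:ring}(3) and Lemma~\ref{lem:product} give
\[
\nrm G_{\calN^1}\aleq m^C(|\mu|+\gmm+\nrm{A'}_{\calX^1})+O(m^{-\infty})\aleq m^C\veps^{0.8}.
\]
By Propositions~\ref{prop:lin} and~\ref{prop:free}(1), the function $h=(1-\calV\calR_{\gmm,\omg})^{-1}G$ satisfies $\nrm h_{\calN^1}\leq1$, and $\nrm{\hat u'}_{\calX^\infty}\leq\veps^{0.7}$. The support and symmetry conditions are clear.

The map is weakly continuous. Indeed, consider a weakly convergent sequence in $\calZ$. By Proposition~\ref{prop:ring}(5), Rellich's theorem and \eqref{eq:forms}, the quantities $\omg$, $\lmb$, $c$ converge, and $\hat\varrho$, $G$ and the source of $\hat A'$ converge weakly. Proposition~\ref{prop:free}(4) then applies to $\hat A'$. The functions $h$ are bounded and supported in a fixed ball, and each of their weak limits solves the limiting equation $h=G+\calV\calR_{\gmm,\omg}h$. This equation has only one solution, so $h$ and $\hat u'$ converge weakly as well. The Schauder--Tychonoff theorem now provides a fixed point.

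At a fixed point we have $\varrho=\hat\varrho$. Since $\chi_{2s}\chi_s=\chi_s$, this means that $j^\circ=c^2\chi_sj[A,u]$, that is, $-\Delta A^\circ=c^2\chi_sJ[A,u]$. Adding the equation for $A'$, we obtain the first equation in \eqref{eq:modified}. Furthermore, $h=G+\calV u'$ and $i\Pi u'=\lmb u^\circ$. This gives \eqref{eq:h}, and hence the second equation.
\end{proof}

\subsection{Elimination of the radial force and the frequency shift}

\begin{lemma}\label{lem:signs}
At any fixed point we have $\tau=0$, $\theta=\frac23+o(1)$, $\Re\lmb=0$ and $\Im\lmb\geq0$. If $\Im\lmb>0$, then $\gmm=\gmm_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:j-diff}, Lemma~\ref{lem:force} applies. If $\tau>0$, then $\hat\theta=\theta$ forces $\theta=\frac34$, and the lemma gives $\tau<0$. If $\tau<0$, then $\theta=\frac12$, and the lemma gives $\tau>0$. Hence $\tau=0$, and consequently $\theta=\frac23+o(1)$.

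Observe that $(u,u^\circ)=1-i\lmb$ and $|\lmb|\aleq\veps^{0.7}$. We pair the second equation in \eqref{eq:modified} with $u^\circ$, and use Proposition~\ref{prop:ring}(3). This gives
\[
\lmb=-\mu(u,u^\circ)+O\big(m^C(\gmm+\nrm{A'}_{\calX^1})\big)+O(m^{-\infty})=-\mu+O(\veps^{0.89}).
\]
If $\Re\lmb\neq0$, then $\hat\mu=\mu$ forces $\mu=\veps^{0.8}\operatorname{sgn}\Re\lmb$, which contradicts this formula. So $\Re\lmb=0$, and $(u,u^\circ)=1+\Im\lmb$.

Now pair the same equation with $\chi_su$ and take the imaginary part. The real potentials drop out. Since $L_{\gmm,\omg}=-\Delta-\omg^2-i\omg\gmm(2x\cdot\nb+3)+\gmm^2(x\cdot\nb+2)(x\cdot\nb+1)$, we obtain
\begin{equation}\label{eq:flux}
(1+\Im\lmb)\Im\lmb=\omg\gmm\int(2\chi_s+x\cdot\nb\chi_s)|u|^2\,\ud x+\Im\int(\nb\chi_s\cdot\nb u)\cdot\overline u\,\ud x+O(m^C\gmm^2).
\end{equation}
On the support of $\nb\chi_s$ we have $u=u'$. Therefore the right-hand side equals $2\omg\gmm(1+o(1))+O(m^C\veps^{1.4})$, which is positive when $\gmm=\veps$. But if $\Im\lmb<0$, then $\hat\gmm=\gmm$ forces $\gmm=\veps$. Hence $\Im\lmb\geq0$. In the same way, $\Im\lmb>0$ forces $\gmm=\gmm_0$.
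\end{proof}

\subsection{The ring must radiate}
The second term on the right-hand side of \eqref{eq:flux} is minus the outgoing flux. The next lemma shows that the first term cannot exceed the flux when $\gmm$ is very small. From now on $m$ is fixed.

\begin{lemma}\label{lem:radiate}
If $\gmm_0$ is sufficiently small, then $\lmb=0$ at every fixed point.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{lem:signs}, there is a sequence of fixed points with $\gmm\to0$, $\tau=0$ and $\lmb\in i(0,\infty)$. We pass to a subsequence along which $\theta$, $\mu$, $\lmb$ converge, $X$ converges weakly, and $A'$, $u'$, $h$ converge weakly on bounded sets. We keep the same notation for the limits. They satisfy $\lmb=i\lmb_2$ with $\lmb_2\geq0$, and
\[
A\in\calX^1,\qquad u\in\calX^\infty,\qquad h\in\calN^1,\qquad (u,u^\circ)=1+\lmb_2 .
\]

We pass to the limit in \eqref{eq:h}. By \eqref{eq:shell}, the contribution to a fixed shell $S_R$ of the part of $h$ in $\{|x|>R_1\}$ is $O_m((R/R_1)^{3/2})$, uniformly along the sequence. On the finitely many remaining shells we apply \eqref{eq:compare}. Hence
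\[
u'=\calR_\omg h,\qquad h=U[A]u+\lmb u^\circ+(\Delta+\omg^2)u^\circ .
\]
Since $u^\circ$ has compact support, $\calR_\omg(-\Delta-\omg^2)u^\circ=u^\circ$. Therefore
\[
u=\calR_\omg g,\qquad g=U[A]u+\lmb u^\circ\in\calN^1 .
\]
As $U[A]$ is real, Theorem~\ref{thm:AK}(1) gives
\[
0\leq\Im(u,g)=-\lmb_2(1+\lmb_2).
\]
So $\lmb=0$ and equality holds, which implies that $u\in L^2$. Thus $u$ is an $L^2$ solution of $-\Delta u-U[A]u=\omg^2u$. By \eqref{eq:embed}, $|A|+|\nb A|\aleq_m\brk x^{-3/2}$. Since $|b|=|A|/r$ and $A$ vanishes on $\{r=0\}$, it follows that $|U[A]|\aleq_m\brk x^{-3/2}$. Theorem~\ref{thm:AK}(2) now gives $u=0$. This contradicts $(u,u^\circ)=1$.
\end{proof}

\subsection{Regularity and conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:ss}]
By Lemmas~\ref{lem:fixed}--\ref{lem:radiate}, there is a fixed point with $\tau=0$ and $\lmb=0$. By \eqref{eq:modified}, the pair $(A,cu)$ is an $H^4$ solution of the profile equations \eqref{eq:profile} in $B_{2T}$.

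We claim that it is smooth. The equations are elliptic in $B_T$, so Lemma~\ref{lem:noloss} shows that $A$ and $u$ are smooth there. Hence $j^\circ=c^2\chi_sj[A,u]$ is smooth, and so are $A^\circ$ and $u^\circ$. Suppose that $A',u'\in H^k$ for some $k\geq4$. By Lemma~\ref{lem:noloss}, the source of $A'$ in \eqref{eq:map} and the function $h$ in \eqref{eq:h} belong to $H^k$. By Proposition~\ref{prop:free}(4), $A',u'\in H^{k+1}$. The claim follows by induction.

By Lemma~\ref{lem:reduction}, the functions
\[
\Big(\frac{-t}T\Big)^{-1}A\Big(\frac{Tx}{-t}\Big),\qquad c\Big(\frac{-t}T\Big)^{-1+i\omg T}u\Big(\frac{Tx}{-t}\Big)
\]
define a smooth solution of \eqref{eq:MKG} in $\{|x|<-2t\}$. It has the required form with $\nu=\omg T$. Since $\theta=\frac23+o(1)$, we have $\gmm\nu=\omg=(\frac13+o(1))m$. Finally, $\int j^\circ>0$, so neither $u$ nor the current vanishes identically in $B_2$. By Maxwell's equations, neither does $F$. The bounds \eqref{eq:rate} follow by scaling.
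\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix one solution $(A,\phi)$ from Theorem~\ref{thm:ss}, and let $N_0=2m+2$. For $N\geq N_0$ and $d\geq5$, we add zero components to $\phi$ and $A$, and let the solution be independent of the additional variables $x''\in\bbR^{d-5}$. Let $\chi$ be a radial cutoff on $\bbR^d$ which equals $1$ on $\overline B_1$ and is supported in $B_{3/2}$. Put
\[
(a,e,f,g)=\chi\cdot(A_x,\rd_tA_x,\phi,\rd_t\phi)\big|_{t=-1}.
\]
The fields $a$ and $e$ are multiples of $K$ by functions of $(r,z,x'')$, so they are divergence free. The charge density of $\phi$ vanishes, so $\Im(f\cdot\overline g)=0$. Hence \eqref{eq:gauss} holds.

Suppose that $(\tilde A,\tilde\phi)$ is a smooth solution on $[-1,0]\times\bbR^d$ with these data at $t=-1$. We apply the gauge transformation $\tilde\chi$ defined by $\Box\tilde\chi=\rd^\mu\tilde A_\mu$ and $(\tilde\chi,\rd_t\tilde\chi)|_{t=-1}=(0,\tilde A_0)$. The new solution satisfies the Lorenz gauge condition, as does $(A,\phi)$, and the two have the same Cauchy data on $\overline B_1$. In this gauge \eqref{eq:MKG} is a system of semilinear wave equations. By finite speed of propagation, the two solutions agree on $\{|x|\leq-t,\ -1\leq t<0\}$. By \eqref{eq:rate}, $|\tilde\phi|$ is then unbounded near the origin, which is a contradiction.

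Since $d>4$, the energy can be made arbitrarily small by scaling. A translation in time completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{2} (1975), 151--218.

\bibitem{Al} M. Alcubierre, J. Barranco, A. Bernal, J. C. Degollado, A. Diez-Tejedor, M. Megevand, D. N\'u\~nez and O. Sarbach, \emph{$\ell$-boson stars}, Class. Quantum Grav. \textbf{35} (2018), 19LT01.

\bibitem{AMN} A. Ambrosetti, A. Malchiodi and W.-M. Ni, \emph{Singularly perturbed elliptic equations with symmetry: existence of solutions concentrating on spheres, I}, Comm. Math. Phys. \textbf{235} (2003), 427--466.

\bibitem{BMR} Y. Bahri, Y. Martel and P. Rapha\"el, \emph{Self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations}, Ann. Henri Poincar\'e \textbf{22} (2021), 1701--1749.

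\bibitem{Bi} P. Bizo\'n, \emph{Formation of singularities in Yang--Mills equations}, Acta Phys. Polon. B \textbf{33} (2002), 1893--1922.

\bibitem{BCS} D. Bonheure, S. Cingolani and S. Secchi, \emph{Concentration phenomena for the Schr\"odinger--Poisson system in $\bbR^2$}, arXiv:2008.08403.

\bibitem{BCV} D. Bonheure, S. Cingolani and J. Van Schaftingen, \emph{The logarithmic Choquard equation: sharp asymptotics and nondegeneracy of the groundstate}, J. Funct. Anal. \textbf{272} (2017), 5255--5281.

\bibitem{BC} T. Buckmaster and J. Chen, \emph{Blowup for the defocusing septic complex-valued nonlinear wave equation in $\bbR^{4+1}$}, arXiv:2410.15619.

\bibitem{CIP} M. Cadiot, A. D. Ionescu and S. Palasek, \emph{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

\bibitem{CST} T. Cazenave, J. Shatah and A. S. Tahvildar-Zadeh, \emph{Harmonic maps of the hyperbolic space and development of singularities in wave maps and Yang--Mills fields}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{68} (1998), 315--349.

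\bibitem{CSV} P. Choquard, J. Stubbe and M. Vuffray, \emph{Stationary solutions of the Schr\"odinger--Newton model---an ODE approach}, Differential Integral Equations \textbf{21} (2008), 665--679.

\bibitem{CW} S. Cingolani and T. Weth, \emph{On the planar Schr\"odinger--Poisson system}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016), 169--197.

\bibitem{EM} D. M. Eardley and V. Moncrief, \emph{The global existence of Yang--Mills--Higgs fields in 4-dimensional Minkowski space, I and II}, Comm. Math. Phys. \textbf{83} (1982), 171--212.

\bibitem{FLS} R. Friedberg, T. D. Lee and A. Sirlin, \emph{Class of scalar-field soliton solutions in three space dimensions}, Phys. Rev. D \textbf{13} (1976), 2739--2761.

\bibitem{HKKL} B. Hartmann, B. Kleihaus, J. Kunz and M. List, \emph{Rotating boson stars in five dimensions}, Phys. Rev. D \textbf{82} (2010), 084022.

\bibitem{Ka} T. Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. \textbf{12} (1959), 403--425.

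\bibitem{KM} S. Klainerman and M. Machedon, \emph{On the Maxwell-Klein-Gordon equation with finite energy}, Duke Math. J. \textbf{74} (1994), 19--44.

\bibitem{KL} J. Krieger and J. L\"uhrmann, \emph{Concentration compactness for the critical Maxwell-Klein-Gordon equation}, Ann. PDE \textbf{1} (2015), Art. 5.

\bibitem{KST} J. Krieger, J. Sterbenz and D. Tataru, \emph{Global well-posedness for the Maxwell-Klein-Gordon equation in $4+1$ dimensions: small energy}, Duke Math. J. \textbf{164} (2015), 973--1040.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. \textbf{227} (2022), 247--413.

\bibitem{MRS} F. Merle, P. Rapha\"el and J. Szeftel, \emph{Stable self-similar blow-up dynamics for slightly $L^2$ super-critical NLS equations}, Geom. Funct. Anal. \textbf{20} (2010), 1028--1071.

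\bibitem{OT} S.-J. Oh and D. Tataru, \emph{Global well-posedness and scattering of the $(4+1)$-dimensional Maxwell-Klein-Gordon equation}, Invent. Math. \textbf{205} (2016), 781--877.

\bibitem{PV} B. Perthame and L. Vega, \emph{Morrey--Campanato estimates for Helmholtz equations}, J. Funct. Anal. \textbf{164} (1999), 340--355.

\bibitem{RV} E. Radu and M. S. Volkov, \emph{Stationary ring solitons in field theory---knots and vortons}, Phys. Rep. \textbf{468} (2008), 101--151.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics, IV}, Academic Press, 1978.

\bibitem{RT} I. Rodnianski and T. Tao, \emph{Global regularity for the Maxwell-Klein-Gordon equation with small critical Sobolev norm in high dimensions}, Comm. Math. Phys. \textbf{251} (2004), 377--426.

\bibitem{SWZ1} F. Shao, D. Wei and Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear wave equation}, arXiv:2405.19674.

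\bibitem{SWZ2} F. Shao, D. Wei and Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.

\bibitem{Tao} T. Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE \textbf{9} (2016), 1999--2030.

\end{thebibliography}

\end{document}
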